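# The distance conjecture for Calabi–Yau Laplace spectra and the Weil–Petersson completion of moduli space

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every moduli space of polarized Calabi–Yau $n$-folds, we show that the Laplace eigenvalues of the Ricci-flat metric satisfy $\lambda_j\le Cj^2e^{-2d/\sqrt n}$, where $d$ is the Weil–Petersson distance from a base point. The exponent is optimal. This proves the Kaluza–Klein form of the Ooguri–Vafa distance conjecture on these spaces. We also identify the Weil–Petersson metric completion with a Zariski open subset of the Baily–Borel compactification.

## 1. Introduction

A *Calabi–Yau manifold* is a projective manifold $X$ of dimension $n\ge2$ with $K_X$ trivial and $H^1(X,\mathcal O_X)=0$. Let $M$ be a positive-dimensional connected component of the coarse moduli space of polarized Calabi–Yau manifolds $(X,L)$. It is a quasi-projective orbifold [Ti, Vi]. For a local holomorphic family of volume forms $\Omega$, put

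$$k=i^{n^2}\int_X\Omega\wedge\bar\Omega,\qquad ds^2=-\sum\partial_a\partial_{\bar b}\log k\;dt_a\,d\bar t_b .$$

This is the Weil–Petersson metric. Let $d(X)$ be the distance from a fixed base point, and let $\widehat M$ be the metric completion. Give $X$ the Ricci-flat metric in $c_1(L)$, whose volume is constant on $M$. Let $0<\lambda_1\le\lambda_2\le\cdots$ be its nonzero Laplace eigenvalues on functions.

We address two problems.

* The distance conjecture of Ooguri and Vafa [OV] predicts an infinite tower of states whose masses decay exponentially in $d$. Do the Kaluza–Klein masses $\sqrt{\lambda_j}$ always form such a tower?
* What is $\widehat M$? Yau proposed it as a first step in compactifying $M$ (see [Zh, §1]), and Wang [W2, §7] raised the problem of matching it with an algebraic moduli space.

### Previous results

For one-parameter degenerations, finite distance is equivalent to bounded diameter, and to the existence of a limit with canonical singularities [W1, W2, To, Ta]. Otherwise $\operatorname{diam}^2\asymp|\log|t||$, as conjectured by Kontsevich–Soibelman and proved by Li–Tosatti [LT]. With the metric asymptotics of [W1], this answers the first question along a fixed algebraic curve, with constants depending on the curve. Numerical evidence is given in [AR]. Candidate towers of a different kind, made of brane charges, are constructed in [GPV].

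In several parameters, Monnee [Mo] recently proved Wang's Hodge-theoretic criterion for a boundary point to be at infinite distance, after partial results of Lee [Le]. That criterion gives no estimate for the spectrum. It also does not say which finite-distance points are identified in $\widehat M$.

Zhang [Zh] constructed a Gromov–Hausdorff enlargement of $M$. It is an increasing union of quasi-projective varieties, and its points are at finite distance.

Bakker, Filipazzi, Mauri and Tsimerman [BFMT] constructed a normal projective *Baily–Borel compactification* $\overline M$, on which a power of the Hodge bundle $H^{n,0}$ extends to an ample line bundle $\mathcal A$. Let $\Sigma\subset\overline M$ be the set of points near which the Hodge norm of a local frame of $\mathcal A$ is unbounded.

### New results

Constants $c,C>0$ depend only on $M$ and on fixed choices. The symbol $\asymp$ means that the ratio of the two sides lies between such constants.

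**Theorem A.** There is a constant $A_n$, depending only on $n$, such that for all $X\in M$ and all $j\ge1$,

$$c\,e^{d(X)/\sqrt n}\le\operatorname{diam}X\le C\,e^{A_nd(X)},\qquad c\,e^{-2A_nd(X)}\le\lambda_j(X)\le Cj^2e^{-2d(X)/\sqrt n}.$$

For every $n\ge3$, the exponent $1/\sqrt n$ cannot be increased.

In the physics normalization the distance is $\sqrt2\,d$. For threefolds the masses therefore decay at rate at least $1/\sqrt6$, the value proposed in [ACE].

**Theorem B.** The set $\Sigma$ is Zariski closed, and on all of $M$,

$$(\operatorname{diam}X)^2\asymp\lambda_1(X)^{-1}\asymp1+\log^+\frac1{\operatorname{dist}(X,\Sigma)}.$$

Here $\operatorname{dist}$ is measured in a projective embedding of $\overline M$, and the right side is $1$ if $\Sigma$ is empty.

**Theorem C.** The identity of $M$ extends to a homeomorphism $\overline M\setminus\Sigma\to\widehat M$. Thus $\widehat M$ has the structure of a normal quasi-projective variety. Its closed balls are compact, and any two of its points are joined by a shortest path.

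We do not determine the best $A_n$, and we do not vary the Kähler class.

### Method

Baues and Cortés [BC] study a moduli space through the cone of volume forms, its potential $k$, and the circle bundle $S=\{k=1\}$, which is locally immersed in the flat space $H^n(X)$. For $n=3$ they show that $S$ is a proper affine hypersphere. Metric questions on the base then become questions of real affine geometry.

Our proof has three main steps, the last of which uses this view of $S$ inside the flat space.

* Comparing $k$ as a Hodge norm with $k$ as a total mass locates a chart carrying a definite fraction of the Ricci-flat volume (§3).
* Averaging $\log k$ over a compact torus reduces the sharp distance bound to real concavity (§5).
* Linear functions on the flat space restrict to height functions on $S$, and these separate the points of the completion (§6).

## 2. Setup and quoted results

### A semistable model

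Apply semistable reduction over a higher-dimensional base [ALT] to a family that is generically finite over $M$. We obtain a morphism $f:Y\to B$ of smooth projective varieties and a simple normal crossing (snc) divisor $D\subset B$ with the following properties.

* The map $f$ is smooth over $B\setminus D$, and $f^{-1}(D)$ is snc.
* A Zariski open set $U\subset B\setminus D$ is finite étale over a dense Zariski open set $M_0\subset M$ and carries the corresponding family $(X_t,L_t)$. Over $U$ there is a family of birational morphisms $Y_t\to X_t$.
* Let $t_1,\dots,t_r$ be coordinates centered at $b\in B$ with $D=\{t_1\cdots t_q=0\}$. Each point of $Y_b$ has centered coordinates $(z,w,t_{q+1},\dots,t_r)$ with $t_j=\prod_{i\in I_j}z_i$ for $j\le q$. The $I_j$ are disjoint nonempty sets.

We call $(|I_j|-1)_{j\le q}$ the *type* of the point.

Put $y_j=-\log|t_j|$ for $j\le q$, and $y_{q+1}=1$. A *sector* is the part of a small punctured polydisc about $b$ where $y_1\ge\cdots\ge y_q$, after reordering. Finitely many sectors cover $B\setminus D$. By continuity, it suffices to prove our estimates at points of $U$ in a single sector.

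### Hodge theory

Fix a Kähler form $\eta$ on $Y$ with rational class. Let $V$ be the primitive part of $H^n(Y_t,\mathbb C)$, with the flat Hermitian form $h(u,v)=i^{n^2}\int u\wedge\bar v$. The squared Hodge norm $\|\cdot\|^2$ equals $(-1)^ph$ on $H^{n-p,p}$.

The form $ds^2$ is smooth and semipositive on $B\setminus D$. Paths in $B\setminus D$ can be perturbed into $U$, so their lengths bound distances in $M$.

The local monodromies are unipotent. Their logarithms $N_1,\dots,N_q$ commute and are skew for $h$. Put $\tau_j=\log t_j/2\pi i$ and $E(t)=\exp\sum\tau_jN_j$. We use the following standard facts.

**(H1)** [Sc, CKS] Applying $E(t)^{-1}$ to the Hodge filtration gives a filtration $F_t$ that extends holomorphically over the polydisc. If $t_j=0$, then $N_jF_t^p\subset F_t^{p-1}$. The filtration $F_b$ and the weight filtration of $\sum N_j$ form a polarized mixed Hodge structure. Each $N_j$ is a morphism of it of type $(-1,-1)$.

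**(H2)** [Ko, Theorem 2.6] The resulting extension of $F^n$ is $f_*\omega_{Y/B}$. A local frame is thus $\Omega=E(t)a(t)$, where $a$ is holomorphic and spans $F^n_t$.

**(H3)** [Ka, §3.4; CKS, §5] Let $W^j$ be the weight filtration of $N_{(j)}=N_1+\cdots+N_j$, centered at $0$. There is a splitting $V=\bigoplus V_l$, indexed by $l\in\{-n,\dots,n\}^q$, with $W^j_m=\bigoplus_{l_j\le m}V_l$. On the sector,

$$\|E(t)v\|^2\asymp\sum_l|v_l|^2\prod_j(y_j/y_{j+1})^{l_j}.$$

In particular, a vector killed by all the $N_j$ has bounded Hodge norm.

**(H4)** [Sc] The form $ds^2$ is at most a constant times the Poincaré metric of the punctured polydisc.

A path in $B\setminus D$ has a lift $\sigma$ to $S=\{k=1\}$ with $h(\sigma',\sigma)=0$. By Griffiths transversality $\sigma'\in H^{n-1,1}$, and $\|\sigma'\|$ is the Weil–Petersson speed. Hence every flat vector $\gamma$ satisfies the height inequality

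$$\left|d\,\frac{|h(\Omega,\gamma)|}{\sqrt k}\right|\le\|\gamma\|\,ds. \tag{1}$$

This inequality is familiar in special geometry and is also used in [Mo].

### Spectral geometry

On a closed $2n$-manifold with $\operatorname{Ric}\ge0$, the estimates of Zhong–Yang, Cheng and Li–Yau [SY, Ch. III] give

$$\lambda_1\ge\frac{\pi^2}{\operatorname{diam}^2},\qquad\lambda_j\le\frac{C_nj^2}{\operatorname{diam}^2},\qquad|\nabla u|^2\le\lambda_1\sup u^2, \tag{2}$$

where $u$ is a first eigenfunction.

## 3. The cone potential

**Lemma 1.** Let $N_J=\sum_{j\in J}N_j$. If $N_J^e\,a(b)=0$, then $N_J^e\,a(t)=0$ for all $t$ near $b$ with $t_j=0$ for every $j\in J$.

*Proof.* Morphisms of mixed Hodge structures are strict, so

$$F_b^{n-e}\cap\operatorname{Im}N_J^e=N_J^eF_b^n=0.$$

Hence $F_t^{n-e}\cap\operatorname{Im}N_J^e=0$ for $t$ near $b$. For the stated $t$, this intersection contains $N_J^ea(t)$ by (H1). ∎

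Thus the condition $N_ja=0$ is open and closed on the component $D_j$ of $D$. Let $Z$ be the union of the components on which it fails, and put

$$\ell(t)=1+\log^+\frac1{\operatorname{dist}(t,Z)}.$$

On a sector at $b\in Z$, let $j_0$ be the first index with $D_{j_0}\subset Z$. Then $\ell\asymp y_{j_0}$. Near $b\notin Z$ we have $\ell\asymp1$.

**Lemma 2.** Let $e_j$ be the largest $e$ with $N_{(j)}^ea(b)\ne0$. Put $e_0=0$ and $m_j=e_j-e_{j-1}$. On the sector,

$$k\asymp\prod_j(y_j/y_{j+1})^{e_j}=\prod_jy_j^{m_j}=:y^m.$$

In particular $c\le k\le C\ell^n$. Near a point outside $Z$, the function $\log k$ extends with Hölder exponent $1/2$.

*Proof.* We have $a(b)\in\ker N_{(j)}^{e_j+1}\subset W^j_{e_j}$ for every $j$. We also have

$$W^j_{e_j-1}\subset\ker N_{(j)}^{e_j}+\operatorname{Im}N_{(j)}.$$

Each summand on the right is a mixed Hodge substructure with $F^n=0$. By strictness, so is their sum over all $j$. Hence $a(b)\notin\sum_jW^j_{e_j-1}$, and the component of $a(b)$ in $V_{(e_1,\dots,e_q)}$ is nonzero. Now (H3) gives the lower bound.

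For the upper bound, the terms of (H3) with all $l_j\le e_j$ are $O(y^m)$. For any other $l$, take the first $j$ with $l_j>e_j$. By Lemma 1, $a(t)_l$ vanishes on $t_1=\cdots=t_j=0$, so $|a(t)_l|\le Ce^{-y_j}$. The corresponding term is at most

$$Ce^{-2y_j}y_j^n\prod_{i<j}(y_i/y_{i+1})^{e_i}\le Cy^m.$$

The bounds $c\le k\le C\ell^n$ follow because $0\le e_j\le n$, with $e_j=0$ for $j<j_0$, and for all $j$ if $b\notin Z$.

Finally let $b\notin Z$. By Lemma 1, $N^\alpha a$ is divisible by $\prod_{\alpha_j>0}t_j$ for each multi-index $\alpha$. Since

$$k=h\Big(\exp\big(\tfrac i\pi\textstyle\sum y_jN_j\big)a,\;a\Big),$$

$k$ is a finite sum of smooth functions times products of factors $t_jy_j^{\alpha_j}$. It is therefore Hölder, and it is bounded below. ∎

The next lemma allows us to pass from one parameter to several.

**Lemma 3.** For each sector at $b$, there is a point of $Y_b$ of type $m$ at which $\Omega$, as a section of $\omega_{Y/B}$, does not vanish.

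*Proof.* The case $q=0$ is clear. In a semistable chart, choose one index $i_j\in I_j$ for each $j$. Call the remaining $z$-coordinates $x_i$, and write $j(i)=j$ for $i\in I_j$. Then $(x,w)$ are coordinates on $Y_t$, and

$$\Omega=g\,\bigwedge_i\frac{dx_i}{x_i}\wedge dw$$

with $g$ holomorphic on the chart. Let $\mathcal T$ be the set of types of points of $Y_b$ at which $\Omega\neq0$.

Take a chart centered at such a point, of type $\mu$. For small fixed $\varepsilon$ and for $t$ near $b$, the fiber contains the region

$$R_t=\Big\{\frac{y_{j(i)}}{4n}<-\log|x_i|<\frac{y_{j(i)}}{2n}\ \text{ for all }i,\quad|w|<\varepsilon\Big\}. \tag{3}$$

Indeed, $|z_{i_j}|\le e^{-y_j/2}$ there. On $R_t$ we have $|g|\asymp1$, so $\int_{R_t}|\Omega|^2\asymp y^\mu$. Hence $k\ge c\sum_{\mu\in\mathcal T}y^\mu$.

We prove a matching upper bound along the ray

$$y_j=s^{(2n+1)^{q-j}},\qquad t_{q+1}=\cdots=t_r=0,\qquad s\to\infty.$$

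Cover $Y_b$ by finitely many small charts. Divide each according to which coordinate $z_{i_j}$ is smallest in each group $I_j$. On one such piece,

$$|z_{i_j}|\le e^{-s/(n+1)},\qquad|t_{j(i)}|\le|x_i|\le1.$$

So replacing $g$ by $g_0=g|_{z_{i_1}=\cdots=z_{i_q}=0}$ changes the integral of $|\Omega|^2$ by $o(1)$.

Group the Taylor series of $g_0$ according to the set $T$ of variables $x_i$ that occur:

$$g_0=\sum_T\Big(\prod_{i\in T}x_i\Big)\,g_T\big((x_i)_{i\in T},w\big).$$

The squared $T$-term has integral at most $C\prod_{i\notin T}y_{j(i)}$. If $g_T\not\equiv0$, then $g_0$ is nonzero at some point where $x_i=0$ exactly for $i\notin T$. This point lies in $Y_b$, and its type $\mu\in\mathcal T$ satisfies $y^\mu=\prod_{i\notin T}y_{j(i)}$. Thus

$$k\le C\sum_{\mu\in\mathcal T}y^\mu+o(1)$$

along the ray.

By Lemma 2, $y^m\asymp y^\mu$ along the ray for some $\mu\in\mathcal T$. This means $\sum_j(m_j-\mu_j)(2n+1)^{q-j}=0$. Since $|m_j-\mu_j|\le2n$, we conclude that $m=\mu$. ∎

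In particular all $m_j\ge0$. For $b\in Z$ we have $m_j=0$ when $j<j_0$, and $m_{j_0}\ge1$. Therefore

$$c\,\ell\le k\le C\ell^n. \tag{4}$$

## 4. The diameter

**Proposition 4.** On $U$ we have $(\operatorname{diam}X_t)^2\asymp\lambda_1(X_t)^{-1}\asymp\ell(t)$.

*Proof.* We adapt the use of cohomological bounds in [LT]. Let $\omega$ be the Ricci-flat form pulled back to $Y_t$. The intersection numbers $\int_{Y_t}\eta^p\wedge\omega^{n-p}$ are independent of $t$. The normalized volume measure of $\omega$ is $\mathfrak m=|\Omega|^2/k$.

Use the chart from Lemma 3. By Lemma 2, the region (3) has $\mathfrak m(R_t)\ge c$. On $R_t$, the measure $\mathfrak m$ is comparable to normalized Lebesgue measure in $(\log x,w)$.

Let $\varphi_i$ be the logarithm of the norm, in a fixed smooth metric, of the canonical section of the component of $f^{-1}(D)$ given locally by $x_i=0$. Then $\varphi_i-\log|x_i|$ is smooth in the chart. The function $t_{j(i)}$ vanishes on that component, so on all of $Y_t$,

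$$|\varphi_i|\le Cy_{j(i)},\qquad-C\eta\le i\partial\bar\partial\varphi_i\le C\eta. \tag{5}$$

*Lower bound for the diameter.* If $b\notin Z$, the fixed volume and Bishop's inequality give $\operatorname{diam}\ge c$.

If $b\in Z$, choose $i$ with $j(i)=j_0$, and put $\varphi=\varphi_i$. By (5),

$$\int_{Y_t}i\partial\varphi\wedge\bar\partial\varphi\wedge\omega^{n-1}=-\int_{Y_t}\varphi\,i\partial\bar\partial\varphi\wedge\omega^{n-1}\le C\ell.$$

On $R_t$, the function $\log|x_i|$ is spread over an interval of length $\asymp\ell$. Hence $\operatorname{Var}_{\mathfrak m}\varphi\ge c\ell^2$.

On $X_t$, the function $\varphi$ is bounded, smooth outside a proper analytic subset, and of finite energy. So it belongs to $W^{1,2}(X_t)$. The Rayleigh principle gives $\lambda_1\le C/\ell$, and (2) gives $\operatorname{diam}^2\ge c\ell$.

*Upper bound for the diameter.* For large fixed $C_1$, (5) shows that

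$$\beta:=C_1\eta+\sum_i\frac{i\partial\bar\partial(\varphi_i^2)}{y_{j(i)}}\ \ge\ \eta+\sum_i\frac{2\,i\partial\varphi_i\wedge\bar\partial\varphi_i}{y_{j(i)}}.$$

On $R_t$ we therefore have $\beta\ge c\beta_0$, where $\beta_0$ is the Kähler form of the flat metric

$$\sum_i\frac{|d\log x_i|^2}{y_{j(i)}}+|dw|^2.$$

Note that $\beta_0^n\asymp\mathfrak m$ on $R_t$. Every $y_{j(i)}$ that occurs is at most $C\ell$. So $(R_t,\beta_0)$ is a product of intervals, circles and a ball, each of diameter at most $C\sqrt\ell$. Its Poincaré constant is at most $C\ell$.

Let $\rho$ be the Ricci-flat distance from an arbitrary point $p\in X_t$. Since $i\partial\rho\wedge\bar\partial\rho\le C\omega$ almost everywhere,

$$\int_{R_t}|d\rho|^2_{\beta_0}\,\beta_0^n\le C\int_{Y_t}\omega\wedge\beta^{n-1}\le C.$$

By the Poincaré and Chebyshev inequalities, there is a number $\rho_0$ such that $|\rho-\rho_0|\le\delta$ on two thirds of the $\mathfrak m$-mass of $R_t$. Here $\delta=C\sqrt\ell$ is independent of $p$.

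If $\rho_0>\delta$, Bishop–Gromov comparison gives

$$c\le\mathfrak m\{|\rho-\rho_0|\le\delta\}\le1-\Big(\frac{\rho_0-\delta}{\rho_0+\delta}\Big)^{2n}\le\frac{4n\delta}{\rho_0}.$$

So in all cases $\rho_0\le C\delta$. Every ball of radius $C\sqrt\ell$ therefore contains two thirds of the mass of $R_t$. Any two such balls meet, so $\operatorname{diam}\le C\sqrt\ell$. The statement about $\lambda_1$ follows from (2). ∎

## 5. Proof of Theorem A

**Lemma 5.** The map $U\to M$ extends to a continuous map $\Psi:B\setminus Z\to\widehat M$.

*Proof.* We use the Morrey argument for Hölder potentials; compare [Li, GGZ]. Near a point outside $Z$, the function $u=-\log k$ is Hölder by Lemma 2. It is plurisubharmonic off $D$, and hence across $D$. Testing against a cutoff shows that $\Delta u$ has mass at most $C\epsilon^{2r-2+1/2}$ on Euclidean balls of radius $\epsilon$.

For $x\in M$, the function $\rho=\min(1,d_{WP}(x,\cdot))$ satisfies $|\nabla\rho|^2\le C\Delta u$ on $U$. It is bounded, so it extends in $W^{1,2}$ across the analytic set $B\setminus U$. By Morrey's growth theorem, $\rho$ is Hölder with exponent $1/4$, uniformly in $x$. Thus $d_{WP}(t,t')\le C|t-t'|^{1/4}$ for nearby $t,t'\in U$, and the map extends. ∎

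**Proposition 6.** On $U$ we have $d\le\frac{\sqrt n}2\log\ell+C$.

*Proof.* Near points outside $Z$, this follows from Lemma 5. Let $b\in Z$ and $J=\{j:D_j\subset Z\}$. Work in a small closed polydisc of radius $e^{-y_0}$, with $y_0>1$. Its subset where $y_j=y_0$ for all $j\in J$ is compact and disjoint from $Z$. By Lemma 5, $d$ is bounded on that subset.

Given $t$, put $\Lambda=\max_{j\in J}y_j\asymp\ell$ and $v_j=(y_j-y_0)/\Lambda\in[0,1]$. For $\theta\in(\mathbb R/2\pi\mathbb Z)^J$ and $s\ge0$, define $\gamma_\theta(s)$ by

$$t_j=\exp(-y_0-v_js+i\theta_j)\qquad(j\in J),$$

keeping the other coordinates of $t$ fixed. Let $\phi(s)$ be the average over $\theta$ of $\log k(\gamma_\theta(s))$. By (4),

$$-C\le\phi(s)\le n\log(1+s)+C.$$

The formula for $\gamma_\theta$ is holomorphic in $s$, and an imaginary shift of $s$ only translates $\theta$. Hence

$$\operatorname{avg}_\theta|\gamma_\theta'(s)|_{WP}^2=-\tfrac14\phi''(s).$$

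So $\phi$ is concave. It is bounded below, so $\phi'\ge0$. Also $\phi'(1)\le\phi(1)-\phi(0)\le C$. Therefore

$$\int_1^\Lambda-s\phi''\,ds=\phi'(1)-\Lambda\phi'(\Lambda)+\phi(\Lambda)-\phi(1)\le n\log\Lambda+C.$$

By Cauchy–Schwarz, the average length of $\gamma_\theta|_{[1,\Lambda]}$ is at most

$$\frac12\Big(\int_1^\Lambda-s\phi''\,ds\Big)^{1/2}\Big(\int_1^\Lambda\frac{ds}s\Big)^{1/2}\le\frac{\sqrt n}2\log\Lambda+C.$$

Choose $\theta$ for which the length satisfies this bound. By (H4), $\gamma_\theta|_{[0,1]}$ has bounded length, and $\gamma_\theta(\Lambda)$ is joined to $t$ by an angular path of bounded length. Since $d$ is bounded at $\gamma_\theta(0)$, the result follows. ∎

**Proposition 7.** The function $\log\lambda_1$ is Lipschitz on $M$, with a constant $2A_n$ depending only on $n$.

*Proof.* Along a smooth path with velocity $v$, trivialize the family so that the metric variation $\dot g$ is given by the harmonic Kodaira–Spencer representative [Su, Ti]. Then $\dot g$ is trace-free, and $\|\dot g\|_{L^2(\mathfrak m)}$ is a universal multiple of $|v|_{WP}$.

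The function $\lambda_1$ is locally Lipschitz along the path. Let $u$ be a first eigenfunction with $\int u^2d\mathfrak m=1$. Wherever $\lambda_1$ is differentiable, the Rayleigh principle gives

$$\dot\lambda_1=-\int\dot g(\nabla u,\nabla u)\,d\mathfrak m.$$

By (2), $|u|\ge\frac12\sup|u|$ on a ball of radius $1/(2\sqrt{\lambda_1})\ge c_n\operatorname{diam}$. This ball has measure at least $c_n'$ by Bishop–Gromov. Hence $\sup|u|\le C_n$, and so $|\nabla u|^2\le C_n'\lambda_1$. It follows that $|\dot\lambda_1|\le2A_n\lambda_1|v|_{WP}$. ∎

Propositions 4 and 6 give $\operatorname{diam}\ge c\,e^{d/\sqrt n}$. Proposition 7 gives $\lambda_1\ge c\,e^{-2A_nd}$. The remaining inequalities of Theorem A follow from (2). We also record

$$\ell\le Ce^{2A_nd}. \tag{6}$$

*Sharpness.* For $n\ge3$, take the mirror family of the degree $n+2$ hypersurfaces in $\mathbb P^{n+1}$ [Ba]. Its moduli space is a curve with a point of maximally unipotent monodromy.

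Near that point, $k$ is a polynomial of degree $n$ in $y$, up to an error that is exponentially small together with its derivatives. So

$$ds=\Big(\frac{\sqrt n}2+O(1/y)\Big)\frac{|d\log t|}y.$$

On this end of $M$ we get $d=\frac{\sqrt n}2\log y+O(1)$. By Proposition 4, $\operatorname{diam}\asymp e^{d/\sqrt n}$ and $\lambda_1\asymp e^{-2d/\sqrt n}$ there. This proves Theorem A. ∎

## 6. Proofs of Theorems B and C

Semistability is no longer needed. Blow up $B$ outside $U$ and enlarge $D$, so that $D=B\setminus U$ is snc. The monodromy stays unipotent, and the extended Hodge bundle pulls back. Lemmas 1, 2 and 5 use only Hodge theory and remain valid.

By Lemma 2, $Z$ is the set of points near which $k$ is unbounded. So the new $Z$ is the preimage of the old one, $\ell$ changes by a bounded factor, and (4) and (6) persist.

By the extension property in [BFMT], the map $U\to M$ extends to a morphism $\pi:B\to\overline M$. Moreover, $\pi^*\mathcal A$ is the corresponding power of the extended Hodge bundle.

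### 6.1 Descent to $\overline M$

**Lemma 8.** Let $O\subset\overline M$ be open, and let $G$ be a continuous map from $\pi^{-1}(O)$ to a Hausdorff space. Suppose $G$ is constant on the connected components of all fibers, and on the whole fibers over $M_0$. Then $G$ descends continuously to $O$.

*Proof.* On a fiber $\pi^{-1}(p)$, the map $G$ takes finitely many values. Choose disjoint neighborhoods of them. By properness, their union contains $G(\pi^{-1}(O'))$ for a small connected neighborhood $O'$ of $p$.

By normality, $O'\cap M_0$ is connected. Its preimage is dense in $\pi^{-1}(O')$, so only one value occurs. Continuity follows because $\pi$ is a quotient map. ∎

Apply this to $u=-\log k$, computed in a frame coming from a local frame of $\mathcal A$. By Lemma 2 and (4), $u$ is continuous with values in $[-\infty,\infty)$, and $u=-\infty$ exactly on $Z$. It is plurisubharmonic, so it is constant on compact connected analytic sets. Hence $u$ descends.

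It follows that $Z=\pi^{-1}(\Sigma)$, and that $\Sigma=\pi(Z)$ is Zariski closed. By the Łojasiewicz inequality,

$$\ell(t)\asymp1+\log^+\frac1{\operatorname{dist}(\pi(t),\Sigma)}.$$

**Theorem B** now follows from Proposition 4. ∎

Next we show that $\Psi$ descends. Take a small embedded disc in a fiber of $\pi$ outside $Z$, and write it as $\{w=0\}$ in coordinates $(\zeta,w)$. The function $u$ is constant on it. As $w\to0$, the functions $u(\cdot,w)$ converge uniformly to that constant. So the mass of $\Delta_\zeta u(\cdot,w)$ on smaller discs tends to zero.

For generic $w$, the parallel disc meets $D$ in a discrete set. For every $x\in\widehat M$, the Dirichlet energy of $d_{WP}(x,\Psi(\cdot,w))$ on smaller discs therefore tends to zero along such $w$. The uniform limit of these functions is constant. Hence $\Psi$ is constant on the disc, and so on the connected components of fibers.

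Lemma 8 now gives a continuous map

$$\Phi:\overline M\setminus\Sigma\to\widehat M$$

extending the identity. By (6), preimages of closed bounded sets are compact. Thus $\Phi$ is closed. Its image is dense, so it is surjective, and closed balls in $\widehat M$ are compact. Since $\widehat M$ is a length space, shortest paths exist.

It remains to prove that $\Phi$ is injective.

### 6.2 Height functions at the boundary

Let $B\xrightarrow{\nu}\widetilde M\to\overline M$ be the Stein factorization of $\pi$. Stratify $B$ according to the set of components of $D$ containing a point.

Let $b\notin Z$. On the stratum through $b$, all the $N_j$ kill $a(t)$, so $k=h(a,a)$ there. Rescale the frame holomorphically so that

$$a(t)=a(b)+\xi(t),\qquad h(a(b),a(b))=1,\qquad h(\xi(t),a(b))=0. \tag{7}$$

**Lemma 9.** If $v$ is tangent to the stratum at $b$ and $d\xi(v)\ne0$, then $h(d\xi(v),d\xi(v))<0$.

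*Proof.* Let $N=\sum N_j$, with weight filtration $W$ centered at $0$. The vectors $a(b)$ and $d\xi(v)$ lie in $F_b^{n-1}\cap\ker N\subset W_0$. Moreover,

$$F_b^{n-1}\cap W_{-1}\subset F_b^{n-1}\cap\operatorname{Im}N=NF_b^n=0.$$

So both vectors have nonzero images in the primitive part of $\operatorname{Gr}^W_0$. This is a Hodge structure of weight $n$, polarized by the original form. The image of $d\xi(v)$ lies in $F^{n-1}$ and is orthogonal to $F^n$. It therefore has type $(n-1,1)$, where $h$ is negative. ∎

By (7), the Levi form of $-\log k$ along the stratum at $b$ is $-h(d\xi,d\xi)$. By Lemma 9, its kernel is the kernel of the Higgs map

$$v\longmapsto\nabla_v\in\operatorname{Hom}(F^n,F^{n-1}/F^n).$$

This map is well defined on the stratum because the residues kill $F^n$. It is algebraic, because it is induced by a logarithmic connection on the projective variety $B$.

Near $b$, define

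$$H_b(t)=\frac{|h(\Omega(t),a(b))|}{\sqrt{k(t)\,k(b)}}.$$

This is the modulus of the height function on $S$ in the direction of the limiting period. The function $2\log H_b$ is a boundary version of Calabi's diastasis [Ca].

The vector $a(b)$ is killed by all the $N_j$. Hence $H_b$ is single-valued and continuous, $H_b(b)=1$, and $\log H_b$ is plurisubharmonic. By (1) and (H3),

$$|dH_b|\le C\,ds\quad\text{on }U\text{ near }b. \tag{8}$$

**Lemma 10.** Let $p\in\widetilde M\setminus\nu(Z)$. The germs $H_b$, for $b\in\nu^{-1}(p)$, come from a single continuous function $H_p$ on a neighborhood of $p$.

*Proof.* Fix $b$ in the fiber and a local irreducible branch of the fiber at $b$. Let $\Gamma$ be a smooth connected dense Zariski open subset of the branch that lies in one stratum.

Let $J$ be the set of $j\le q$ with $t_j\ne0$ on $\Gamma$. At $t\in\Gamma$, the limiting period vector is

$$a'(t)=\exp\Big(\sum_{j\in J}\tau_jN_j\Big)a(t).$$

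The function $\log k$ is pluriharmonic on $\Gamma$, because $u$ is constant on the fiber. By Lemma 9, the line $\mathbb Ca'(t)$ is constant under continuation along $\Gamma$.

Approach $b$ along a real analytic arc in $\Gamma$. On this arc $\tau_j=O(y_j)$, and $N^\alpha a$ is divisible by $\prod_{\alpha_j>0}t_j$. So $a'(t)\to a(b)$, and the constant line is $\mathbb Ca(b)$.

Since the $N_j$ kill $a(b)$, we obtain $a(t)\in\mathbb Ca(b)$ on $\Gamma$. By continuity this holds on the whole fiber near $b$. Thus $H_{b'}=H_b$ near $b'$, for every point $b'$ of the fiber close to $b$.

The germs therefore glue on a neighborhood of the compact fiber. The logarithm of the glued function is plurisubharmonic, so it is constant on the nearby fibers of $\nu$, which are compact and connected. Hence the function descends. ∎

**Lemma 11.** Let $Q\subset\widetilde M$ be an irreducible subvariety of positive dimension, not contained in $\nu(Z)$. For all $p$ in a nonempty Zariski open set $Q^\circ\subset Q$, the function $H_p|_Q$ has a strict local minimum at $p$.

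*Proof.* Choose an irreducible subvariety $Q'\subset B$ that maps generically finitely onto $Q$. Choose a smooth dense Zariski open set $Q_1\subset Q\setminus\nu(Z)$ over which $Q'$ is finite étale and lies in one stratum.

The pullback of $\mathcal A$ to $\widetilde M$ is ample, and its Hodge metric is smooth along $Q_1$. By the discussion after Lemma 9, the set $Q^\circ\subset Q_1$ where its curvature is positive definite is Zariski open.

To see that $Q^\circ$ is nonempty, choose sections $s_i$ of a high power of this bundle that vanish on $\nu(Z)\cup(Q\setminus Q_1)$ and embed the complement in projective space. By (4), the Hodge norm grows at most like a power of $\ell$. So $\sum\|s_i\|^2$ is continuous on $Q$ and vanishes outside $Q_1$.

This function attains its maximum at a point of $Q_1$, where

$$i\partial\bar\partial\log\sum\|s_i\|^2\le0.$$

At that point the curvature dominates a positive multiple of the Fubini–Study form. Hence $Q^\circ\ne\emptyset$.

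Now let $p\in Q^\circ$, and let $b\in Q'$ lie above it. By (7), on $Q'$ near $b$,

$$H_b^{-2}=1+h(\xi,\xi).$$

Here $\xi$ is holomorphic, $\xi(b)=0$, and $h(d\xi,d\xi)$ is negative definite on $T_bQ'$. So $H_b>1$ on a punctured neighborhood of $b$ in $Q'$. ∎

### 6.3 Injectivity

Suppose that $\Phi(x)=\Phi(x')$ with $x\ne x'$. Then there are paths in $M$ whose lengths tend to zero and whose endpoints tend to $x$ and $x'$. Perturb them into $M_0$ and lift them to $U\subset\widetilde M$.

A subsequence converges, in the Hausdorff topology on compact subsets of $\widetilde M$, to a compact connected set $K$ with more than one point. By (6), $K$ is disjoint from $\nu(Z)$.

Let $Q$ be an irreducible component of the Zariski closure of $K$. It has positive dimension, because that closure is connected and is not a point. By Zariski density, there is a point $p\in K\cap Q^\circ$ that lies on no other component.

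By Lemmas 10 and 11, $p$ has a small open neighborhood $O$ such that:

* $H_p$ is defined near $\overline O$ and satisfies (8) there;
* $H_p>1$ on $(K\cap\overline O)\setminus\{p\}$;
* $K\not\subset\overline O$.

The lifted paths pass arbitrarily close to $p$ and also leave $\overline O$. After taking a subsequence, they therefore contain subarcs in $\overline O$ whose endpoints converge to $p$ and to a point $p'\in K\cap\partial O$.

The lengths of these subarcs tend to zero. So (8) gives $H_p(p')=H_p(p)=1$, a contradiction.

Thus $\Phi$ is a continuous closed bijection, and **Theorem C** is proved. ∎
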